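# SDEs with fractional noise and Gaussian drift beyond the Young regime: well-posedness and regularity of the density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study SDEs driven by additive fractional Brownian motion with Hurst parameter $H\in(0,1)$, whose drift is a sample of a periodic Gaussian field of regularity $\gamma<0$. The law of the field is invariant under translations and under $x\mapsto-x$. Nothing is assumed about its divergence or its time correlations. In dimension $d\ge2$, if $\gamma>\max\{1-\frac1H,-\frac1{2H}\}$, then for almost every drift the regularized equations converge in law to a weak solution, which does not depend on the regularization and has a Hölder continuous density. For $H\ge\frac12$ this is the whole scaling-subcritical regime, and for $H\le\frac12$ the threshold is optimal. Without the reflection symmetry, the result fails below the Young threshold $\frac12-\frac1{2H}$.

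**MSC2020 subject classification:** 60H50, 60H10, 60G22, 60K37.

## 1. Introduction

Consider the equation
$$X_t=x+\int_0^tb_s(X_s)\,ds+B_t,\qquad t\in[0,1],\tag{1.1}$$
where $B$ is an $\mathbb R^d$-valued fractional Brownian motion (fBm) and $b_s$ is a distribution in the Besov space $\mathcal B^\gamma_\infty$. The noise dominates the drift at small scales when $\gamma>1-\frac1H$, see [13]. A basic question, pointed out again by Anzeletti, Galeati, Richard and Tanré [1], is how much of this subcritical range supports a solution theory.

For $\gamma>1-\frac1{2H}$, equation (1.1) is strongly well posed [8, 13]. In that range, [1] proves Besov regularity of the law and, for $H<\frac12$, Gaussian bounds. Hess-Childs and Rowan [17] showed that the pathwise theory breaks down below this exponent; for drifts in Lebesgue spaces, see [5]. Weak solutions exist in the larger *Young regime* $\gamma>\frac12-\frac1{2H}$ [13]. There, Butkovsky and Mytnik [6] proved uniqueness in law for autonomous drifts and $H\le\frac12$.

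For $H\ne\frac12$, we know of no result for typical drifts below the Young regime. There are two obstacles.

a) At second order in $b$, the small scales create a velocity proportional to $\sum_k i|k|^{-1/H}(k\cdot\hat b(-k))\hat b(k)$. Outside the Young regime this sum does not converge absolutely. As $\gamma\downarrow1-\frac1H$, similar divergences appear at arbitrarily high orders.

b) For Brownian noise, such terms are treated through the Kolmogorov equation. This gives $\gamma>-\frac23$ for enhanced drifts [10, 7], and $\gamma>-1$ under conditions on $\operatorname{div}b$ [14, 16]. Regularity structures [15, 9] provide a general theory for that PDE. Fractional Brownian motion is not Markovian, so there is no such PDE on $\mathbb R^d$.

We overcome both obstacles for Gaussian drifts. Our results are:

i) well-posedness in law for almost every drift, down to the scaling threshold when $H\ge\frac12$ and $d\ge2$ (Theorem 1.2);

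ii) Hölder regularity and Gaussian short-time behaviour of the density (Theorem 1.4);

iii) counterexamples showing that the symmetry assumption is needed, and that for $H<\frac12$ the true threshold lies above the one predicted by scaling (Theorem 1.5).

### 1.1 Well-posedness

The drift and the noise are independent, with laws $\mathbf P$ and $\mathbb P$. Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ and $\langle k\rangle=1\vee|k|$. A real, centred, jointly measurable Gaussian field $f_t(x)=\sum_{k\in\mathbb Z^d}\hat f_t(k)e^{ik\cdot x}$ is *stationary* if
$$\mathbf E[\hat f_t(k)\otimes\hat f_{t'}(k')]=\mathbf 1_{k+k'=0}\,C_{t,t'}(k).$$
It is *even* if moreover $C_{t,t'}(k)=C_{t,t'}(-k)$. Set
$$[f]_\gamma=\sup_{t,k}\,\langle k\rangle^{\gamma+d/2}\|\hat f_t(k)\|_{L^2(\mathbf P)}.$$
If this is finite, then almost surely $f\in L^q([0,1];\mathcal B_\infty^{\gamma-\varepsilon})$ for all $q<\infty$ and $\varepsilon>0$.

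**Assumption 1.1.** $H\in(0,1)$, and $b$ is an even $\mathbb R^d$-valued Gaussian field with $[b]_\gamma<\infty$ for some $\gamma\in(\gamma_c,0)$, where
$$\gamma_c=\max\Big\{1-\frac1H,\,-\frac1{2H}\Big\}\ \text{ if }d\ge2,\qquad\gamma_c=\max\Big\{1-\frac1H,\,\frac14-\frac1{2H}\Big\}\ \text{ if }d=1.$$

A stationary time-independent field is automatically even if $d=1$, if its components are independent, or if it is the gradient of a stationary field.

A *cutoff* is a bounded, even, rapidly decaying function $\chi:\mathbb R^d\to\mathbb R$ with $|\chi(k)-1|\le C|k|$. This covers sharp Fourier truncations and convolutions with even Schwartz mollifiers. Define $b^n$ by $\hat b^n_t(k)=\chi(k/n)\hat b_t(k)$, and let $X^n$ be the classical solution of (1.1) with drift $b^n$.

**Theorem 1.2.** *Let Assumption 1.1 hold and let $\chi$ be a cutoff. For $\mathbf P$-almost every $b$, the following hold for every $x\in\mathbb R^d$.*

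*(a) The law of $(X^n,B)$ converges weakly on $C([0,1];\mathbb R^{2d})$ to the law of a pair $(X,B)$. Any two cutoffs give, $\mathbf P$-almost surely, the same limits.*

*(b) The limit is a weak solution of (1.1): $B$ is an fBm for the filtration generated by $(X,B)$, and*
$$\sup_{t\le1}\Big|X_t-x-\int_0^tb^n_s(X_s)\,ds-B_t\Big|\to0\quad\text{in probability}.$$
*Moreover, $X-B$ is $\alpha$-Hölder continuous for every $\alpha<1+\gamma H$.*

*Finally, view the positions as points of $\mathbb T^d$. For $0<t_1<\dots<t_m\le1$, $\rho<\min\{1,\gamma-\gamma_c\}$ and $M<\infty$,*
$$\Big\|\sup_x\big\|\mathcal L(X^n_{t_1},\dots,X^n_{t_m})-\mathcal L(X_{t_1},\dots,X_{t_m})\big\|_{TV}\Big\|_{L^M(\mathbf P)}\le Cn^{-\rho}.\tag{1.2}$$

Uniqueness here means independence of the approximation, in the spirit of the admissible solutions of [1]. Proposition 4.2 extends it to general even Gaussian approximations. We do not claim uniqueness among all processes satisfying (b). Outside the Young regime, weak formulations of that kind can be ill posed even for Brownian noise [18].

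**Remark 1.3.** Let $b$ be spatial white noise, so that $\gamma=-d/2$. The strong theory requires $H<\frac1{d+2}$, and the Young regime is $H<\frac1{d+1}$. For $d\ge2$, Theorem 1.2 covers $H<\frac1d$. For $d=1$ it constructs a periodic fractional version of the Brox diffusion [4] for all $H<\frac23$, which is exactly the subcritical range. For the gradient of the planar Gaussian free field, it covers $H<\frac12$ instead of $H<\frac13$.

The proof has two parts. First, we cut the drift off at frequency $\Lambda$ and expand the transition kernel over an interval of length $\tau$, conditionally on the increments of $B$ on *both* sides of that interval. The $N$-th term has relative size $\tau^{N(1-H+\gamma H)}$, up to a factor $\Lambda^\varepsilon$. The nested divergences are removed all at once by averaging over a finite group of reflections.

Second, we take $\tau$ to be a very small negative power of $\Lambda$. An expansion of fixed finite order is then accurate to any prescribed power of $\Lambda$. Thanks to the two-sided conditioning, the errors made on different intervals simply add up in total variation. The series never has to be summed, and neither a PDE nor a sewing lemma is needed.

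Several ingredients have classical origins. Stopping a Duhamel expansion by a contraction bound is familiar from Erdős and Yau [11]. The scale-by-scale count of momenta follows [12]. The use of symmetry to cancel the effective velocity of a random medium goes back to [3, 20]. Our novelty claim concerns $H\neq\frac12$.

### 1.2 Regularity of the density

Let $\mathfrak g_t$ be the density of $B_t$ on $\mathbb T^d$, and put
$$\delta=\gamma-1+\frac1H>0.$$

**Theorem 1.4.** *Under Assumption 1.1, for every $t\in(0,1]$, the law of $X_t$ on $\mathbb T^d$ has $\mathbf P$-almost surely a density $p_t(x,\cdot)$ for all $x$. For $0<\eta<\delta$, $\varepsilon>0$ and $M<\infty$,*
$$\Big\|\sup_x\|p_t(x,\cdot)-\mathfrak g_t(\cdot-x)\|_{\mathcal B^\eta_\infty}\Big\|_{L^M(\mathbf P)}\le C\,t^{-H(d+\eta)}\,t^{H\delta-\varepsilon}.$$

The exponent $\delta$ is the one obtained in [1, Theorem 1.2], there in the weaker scale $\mathcal B_1^\eta$ and for $\gamma>1-\frac1{2H}$. Taking $\eta$ small shows that $p_t$ is asymptotic to the Gaussian density on $\{|y-x|\lesssim t^H\}$. We do not obtain Gaussian bounds far from the diagonal.

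### 1.3 Optimality

**Theorem 1.5.** *In each case below there is a Gaussian field $b$ with $[b]_\gamma<\infty$ such that, for $\chi=\mathbf 1_{|k|\le1}$ and any fixed $x$, the laws of $X^n$ are $\mathbf P$-almost surely not tight.*

*(a) $H\in(0,1)$ and $\gamma<\frac12-\frac1{2H}$, with $b$ stationary.*

*(b) $H\le\frac12$ and $\gamma<-\frac1{2H}$, with $b$ even.*

By (a), Theorem 1.2 cannot follow from a statement about all drifts of a given regularity. By (b), $\gamma_c$ cannot be lowered when $d\ge2$ and $H\le\frac12$. We make no optimality claim for $d=1$.

**Organization of the paper.** Section 2 collects notation and properties of fBm. Section 3 contains the main estimate, a bound on Duhamel terms of every order. Section 4 turns it into a stability estimate. Theorems 1.2 and 1.4 are proved in Section 5, and Theorem 1.5 in Section 6. Appendix A proves the properties of fBm.

## 2. Preliminaries

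### 2.1 Notations and definitions

We write $\|\cdot\|_M$ for the norm of $L^M(\mathbf P\otimes\mathbb P)$, $\Pi_\Lambda$ for the Fourier projection on $\{|k|\le\Lambda\}$, and $\Delta_j$ for the Littlewood–Paley blocks [2]. Constants may depend on $H,d,\gamma$ and on the orders of moments and expansions, but never on $\Lambda$ or on the time interval.

Put $a=-\gamma$ and $\sigma=(a-\delta)_+$. Then $a+\delta=\frac1H-1$, and $\gamma>\gamma_c$ gives
$$\sigma<\min\Big\{1,\ \frac1H-1,\ \frac d2\Big\},\qquad\text{hence}\qquad2\sigma H<1.\tag{2.1}$$

An *extended drift* is an even Gaussian field $f=(b,g)$ with values in $\mathbb R^d\times\mathbb R$. The component $g$ serves to record additive functionals of the solution. Several extended drifts appearing together are always assumed to form one even Gaussian field. For $\mu\ge1$, set $[f]_{\gamma,\mu}=[b]_\gamma+\mu^{-1}[g]_\gamma$. For a kernel $K$ on $\mathbb T^d\times\mathbb T^d$, set
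$$|K|_\mu=\sup_x\big(\|K(x,\cdot)\|_{L^\infty}+\mu^{-\delta}\|K(x,\cdot)\|_{\mathcal B^\delta_\infty}\big).$$

### 2.2 Two-sided conditioning of fBm

Let $\mathcal G_{s,t}$ be generated by the increments of $B$ over subintervals of $[0,s]$ and of $[t,1]$. Conditional expectations given $\mathcal G_{s,t}$ are taken with respect to the Gaussian conditional law. For an interval $J=[u,v]$, let $\xi_J$ be one fixed coordinate of $|J|^{-H}(B_v-B_u)$.

**Lemma 2.1.** *Let $J,J'\subset[s,t]$ be intervals and let $D>0$.*

*(a) If $p:[s,t]\to\mathbb R^d$ is a step function equal to $p_J$ on $J$, then $\operatorname{Var}(\int_s^tp\cdot dB\mid\mathcal G_{s,t})\ge c|p_J|^2|J|^{2H}$.*

*(b) If both endpoints of $J'$ are at distance at least $D$ from $J$, then $|\mathbb E\xi_J\xi_{J'}|\le C(|J|/D)^{1-H}$.*

*(c) If $\operatorname{dist}(J,J')\ge D$, then $|\mathbb E\xi_J\xi_{J'}|\le C(|J||J'|/D^2)^{1-H}$.*

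*(d) If $\operatorname{dist}(J,\{s,t\})\ge D$, then $\|\mathbb E[\xi_J|\mathcal G_{s,t}]\|_2\le C(|J|/D)^{1-H}$.*

Part (a) is a form of local nondeterminism, cf. [19]. The proof is in Appendix A.

## 3. Bounds on the Duhamel terms

Fix $0\le s<t\le1$ and extended drifts $f^j=(b^j,g^j)$, $1\le j\le N$, with $f^j=\Pi_\Lambda f^j$. Let $\mathsf T_{r,r'}F=F(\cdot+B_{r'}-B_r)$ and $V^j_r=b^j_r\cdot\nabla+ig^j_r$. Denote by $K^N_{s,t}$ the kernel of
$$F\mapsto\int_{s<r_1<\dots<r_N<t}\mathbb E\big[\mathsf T_{s,r_1}V^1_{r_1}\mathsf T_{r_1,r_2}\cdots V^N_{r_N}\mathsf T_{r_N,t}F\,\big|\,\mathcal G_{s,t}\big]\,dr.$$

**Proposition 3.1.** *Let $\mu=(t-s)^{-H}\le\Lambda$ and $[f^j]_{\gamma,\mu}\le1$ for all $j$. For all $N\geq0$, $M<\infty$ and $\varepsilon>0$,*
$$\big\|\,|K^N_{s,t}|_\mu+\Lambda^{-1}|\nabla_xK^N_{s,t}|_\mu\big\|_M\le C\Lambda^\varepsilon\mu^{d-N\delta}.$$

The rest of this section proves the proposition.

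### 3.1 Wick expansion

Given $p_0,\dots,p_N\in\mathbb Z^d$, put $k_j=p_{j-1}-p_j$. Let $p$ be the step function equal to $p_j$ on $[r_j,r_{j+1})$, where $r_0=s$ and $r_{N+1}=t$. Then
$$K^N_{s,t}(x,y)=\sum_{p_0,\dots,p_N}\frac{e^{i(p_0\cdot x-p_N\cdot y)}}{(2\pi)^d}\int\prod_{j=1}^Ni\big(\hat b^j_{r_j}(k_j)\cdot p_j+\hat g^j_{r_j}(k_j)\big)\,\mathbb E\big[e^{i\int_s^tp\cdot dB}\big|\mathcal G_{s,t}\big]\,dr.$$
Only $|k_j|\le\Lambda$ contribute, so by Lemma 2.1(a) the series converges with all its derivatives.

Let $K[\phi]$ be the same expression with $e^{i(p_0\cdot x-p_N\cdot y)}$ replaced by $\phi(p_0,p_N)$, where
$$|\phi(p,q)|\le(1+|q|/\mu)^\delta\big(1+(|p|+|q|)/\Lambda\big)^2.\tag{3.1}$$
We will show that, for every even integer $M$,
$$\|K[\phi]\|_M\le C\log^C(2\Lambda)\,\mu^{d-N\delta}.\tag{3.2}$$

This implies the proposition. Indeed, (3.2) bounds the moments of $\Delta_i^x\Delta_j^yK^N_{s,t}$ at every point. Bernstein's inequality then gives
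$$\big\|\,\|\Delta^x_i\Delta^y_jK^N_{s,t}\|_{L^\infty}\big\|_M\le C\,\frac{2^{(i+j)d/M}\log^C(2\Lambda)\,\mu^{d-N\delta}}{(1+2^j/\mu)^\delta(1+(2^i+2^j)/\Lambda)^2}.$$
Multiply by $(1+2^j/\mu)^\delta(1+2^i/\Lambda)$ and sum over $i,j$. For $M>2d$ this costs a factor $C\Lambda^{2d/M}$, and $M$ can be taken arbitrarily large.

To prove (3.2), expand $|K[\phi]|^M$ as a product of $M$ factors. After reversing all momenta, a conjugated factor has the same form, with $-g^j$ in place of $g^j$ and another weight satisfying (3.1).

Represent the $l$-th factor by a *chain* of $N$ vertices and $N+1$ edges. A vertex $v$ carries a time $r_v$ and a jump $k_v$. An edge $e$ carries a momentum $p_e$ and a time interval of length $\ell_e$. We write $e(v)$ for the edge following $v$, $p^l$ for the step function of chain $l$, and
$$P_e=\mu\vee|p_e|.$$

Let $B^1,\dots,B^M$ be conditionally independent copies of $B$ given $\mathcal G_{s,t}$. By Wick's theorem, $\|K[\phi]\|_M^M$ is a constant multiple of the sum, over all pairings $\pi$ of the $MN$ vertices, of $\int\sum_pA(p,r)\,dr$, where
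$$A(p,r)=\prod_l\phi_l\prod_{\{v,w\}\in\pi}\mathcal C_{vw}(k_v)\big[(p_{e(v)},\mu),(p_{e(w)},\mu)\big]\;e^{-\mathcal V/2},\qquad\mathcal V=\operatorname{Var}\sum_l\int_s^tp^l\cdot dB^l.$$
The sum runs over *configurations* $p$, that is, families of momenta with $k_v+k_w=0$ and $|k_v|\le\Lambda$ for all $\{v,w\}\in\pi$. The weight $\phi_l$ is evaluated at the first and last momenta of chain $l$. The bilinear form $\mathcal C_{vw}(k)$ on $\mathbb R^{d+1}$ depends on $r_v,r_w$. It is **even in $k$** and has norm at most $C\langle k\rangle^{2a-d}$.

By Lemma 2.1(a) and conditional independence,
$$\mathcal V\ge c(Z^2-1),\qquad Z:=1\vee\max_eP_e\ell_e^H.\tag{3.3}$$
From now on $\pi$ is fixed.

### 3.2 Cancellations

A *block* is a nonempty set of consecutive vertices of one chain which is a union of pairs of $\pi$, and which cannot be cut into two smaller sets of this kind.

Two blocks are disjoint or nested, and if $J\subsetneq I$, then $J$ contains neither the first nor the last vertex of $I$. Otherwise $I\cap J$ and $I\setminus J$ would cut $I$. In particular, each edge borders at most two blocks.

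The *inner edges* of $I$ are those joining two of its vertices. Their number, $|I|-1$, is **odd**. The two edges bordering $I$ carry the same momentum $p_I$. Define
$$P_I=\mu\vee|p_I|,\qquad Q_I=\min_{e\text{ inner}}P_e,\qquad\lambda_I=\min\{1,P_I/Q_I\}.$$
Let $\ell_I$ be the length of the time span of $I$, and let $D_I$ be the smaller length of its two bordering edges. Finally, put
$$W(p)=\prod_l|\phi_l|\prod_{\{v,w\}\in\pi}\langle k_v\rangle^{2a-d}\prod_{I\text{ block}}\lambda_I^\sigma,\qquad\Psi(z)=(1+z^{-2\sigma})e^{-cz^2}.$$

**Lemma 3.2.** *For all values of the times,*
$$\Big|\sum_pA(p,r)\Big|\le C\sum_pW(p)\prod_vP_{e(v)}\prod_e\Psi(P_e\ell_e^H).$$

The gain over the triangle inequality is the factor $\prod_I\lambda_I^\sigma$.

*Proof.* **Step 1: grouping the configurations.** For a block $I$, let $R_I$ replace $p_e$ by $2p_I-p_e$ on its inner edges. This reverses $k_v$ for $v\in I$ and keeps the other jumps. The maps $R_I$ are commuting involutions of the set of configurations. They preserve the factors $\phi_l$ and, by evenness, the forms $\mathcal C_{vw}(k_v)$.

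Fix a small constant $\theta_0\le\frac14$, to be chosen in Step 3. On one orbit of the group generated by the $R_I$, the ratios $P_J/Q_J$ take a bounded number of values. We can therefore choose $\theta\in[c\theta_0,\theta_0]$, depending only on the orbit, such that none of these values lies in $(\theta,4\theta]$. Call $I$ *isolated* if
$$P_I/Q_I\le\theta\qquad\text{and}\qquad\ell_I/D_I\le\theta_0.$$

If $I$ is isolated, $R_I$ changes each $P_e$ by a factor at most $2$, and each ratio $P_J/Q_J$ by a factor at most $4$. By the choice of $\theta$, it does not change the family $\mathcal F$ of isolated blocks.

Hence the configurations split into classes $\{p(\omega):\omega\in\{\pm1\}^{\mathcal F}\}$. Here $p(\omega)$ is obtained from a base configuration $p$ by applying the $R_I$ with $\omega_I=-1$. Within a class, each $P_e$ varies by a bounded factor. It suffices to bound the mean of $A$ over one class.

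**Step 2: a norm on the cube.** For $I\in\mathcal F$ and $\mathcal A\subset\mathcal F$, set
$$w_I=\max\big\{P_I/Q_I,\ (\ell_I/D_I)^{1-H}\big\}\le\theta_0^{1-H},\qquad w_{\mathcal A}=\prod_{I\in\mathcal A}w_I,\qquad\omega_{\mathcal A}=\prod_{I\in\mathcal A}\omega_I.$$
For $h(\omega)=\sum_{\mathcal A}h_{\mathcal A}\omega_{\mathcal A}$, define $\|h\|_*=\sum_{\mathcal A}|h_{\mathcal A}|/w_{\mathcal A}$. Since $w_I\le1$, this norm is submultiplicative.

Call *nodes* the members of $\mathcal F$ and the $M$ chains. They form a forest under inclusion, where a chain counts as strictly larger than each of its blocks. For a chain, all edges count as inner and $p_I=0$. A vertex is *owned* by the smallest node containing it, and an edge by the smallest node to which it is inner.

For a node $I$, let
$$u_I(r)=\sum_{v\text{ owned by }I}k_v\mathbf 1_{r<r_v},$$
and add the last momentum of the chain if $I$ is a chain. This function vanishes outside the span of $I$. It equals $p_e-p_I$ on an edge $e$ owned by $I$, and $p_J-p_I$ on the span of a child $J$. We have
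$$p^l(\omega)=\sum_{I\text{ node in chain }l}s_Iu_I,\qquad s_I=\prod_{L\in\mathcal F,\ L\supseteq I}\omega_L.$$
Moreover $s_Is_J=\omega_{\mathcal A(I,J)}$, where $\mathcal A(I,J)$ is the set of $L\in\mathcal F$ containing exactly one of $I,J$.

If $I_0\subsetneq\dots\subsetneq I_m$ are blocks, the edges bordering $I_i$ are inner to $I_{i+1}$. So $D_{I_i}\le\ell_{I_{i+1}}$ and $Q_{I_{i+1}}\le P_{I_i}$. Therefore
$$\frac{\ell_{I_0}}{D_{I_m}}\le\prod_{i=0}^m\frac{\ell_{I_i}}{D_{I_i}},\qquad\frac{P_{I_m}}{Q_{I_0}}\le\prod_{i=0}^m\frac{P_{I_i}}{Q_{I_i}}.\tag{3.4}$$

**Step 3: the Gaussian factor.** For a node $I$ in chain $l$, let $G_I=\int_s^tu_I\cdot dB^l$. Cut the span of $I$ at the vertices it owns. On each resulting piece, $u_I$ is constant and bounded by $2P_e$, where $e$ is any owned edge in the piece. The span of a child is shorter than its bordering edges, so the length of a piece is comparable to that of its longest owned edge. Thus $G_I$ is a sum of boundedly many normalized increments over the pieces, with coefficients at most $CZ$.

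We claim that, for distinct nodes,
$$|\operatorname{Cov}(G_I,G_J)|\le CZ^2w_{\mathcal A(I,J)},\tag{3.5}$$
with $C$ independent of $\theta_0$. Let $I'$ and $J'$ be the largest members of $\mathcal A(I,J)$ containing $I$ and $J$ respectively, when they exist. There are three cases.

- If $I\subsetneq J$, the endpoints of the pieces of $J$ are at distance at least $D_{I'}$ from the span of $I$. Lemma 2.1(b) gives the bound $CZ^2(\ell_I/D_{I'})^{1-H}$.
- If $I$ and $J$ are disjoint and in the same chain, their spans are at distance at least $D_{I'}\vee D_{J'}$. Lemma 2.1(c) gives $CZ^2(\ell_I/D_{I'})^{1-H}(\ell_J/D_{J'})^{1-H}$.
- If they are in different chains, the covariance equals that of $\mathbb E[G_I|\mathcal G_{s,t}]$ and $\mathbb E[G_J|\mathcal G_{s,t}]$. The first has $L^2$ norm at most $CZ$ if $I$ is a chain, and at most $CZ(\ell_I/D_{I'})^{1-H}$ otherwise, by Lemma 2.1(d). The same holds for $J$.

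In each case, (3.4) yields (3.5).

Now $\mathcal V(\omega)=\sum_{I,J}\omega_{\mathcal A(I,J)}\operatorname{Cov}(G_I,G_J)$. The terms that depend on $\omega$ have total size at most $C\theta_0^{1-H}Z^2$. For real $z$ and $\mathcal A\neq\emptyset$,
$$\|e^{z\omega_{\mathcal A}}\|_*=\cosh z+|\sinh z|/w_{\mathcal A}\le e^{|z|}(1+|z|/w_{\mathcal A}).$$
Together with (3.3) and (3.5), this gives, for $\theta_0$ small enough,
$$\|e^{-\mathcal V/2}\|_*\le CZ^C\exp\big(-cZ^2+C\theta_0^{1-H}Z^2\big)\le Ce^{-c'Z^2}.\tag{3.6}$$

**Step 4: the vertex factors.** Let the edge $e$ be owned by $I$. Then
$$s_I\,(p_e(\omega),\mu)=\sum_{J\supseteq I}\omega_{\mathcal A(I,J)}\big(u_J|_e,\ \mu\mathbf 1_{J\text{ is a chain}}\big).$$
The term $J=I$ has size at most $CP_e$. For $J\supsetneq I$, the term has size at most $CP_{I'}$, where $I'$ is the child of $J$ containing $I$. By (3.4) and $Q_I\le P_e$, this is at most $CP_ew_{\mathcal A(I,J)}$. Hence $\|s_I(p_e(\omega),\mu)\|_*\le CP_e$.

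Multiply the signs $s_I$ over all edges of the form $e(v)$. Each $\omega_L$ occurs once for every inner edge of $L$, hence an odd number of times. The product is therefore $\omega_{\mathcal F}$. It follows that $A(p(\omega),r)=\omega_{\mathcal F}h(\omega)$, with
$$\|h\|_*\le C\prod_l|\phi_l|\prod_\pi\langle k_v\rangle^{2a-d}\prod_vP_{e(v)}\;e^{-c'Z^2}.$$
The mean of $A$ over the class is $h_{\mathcal F}$, and $|h_{\mathcal F}|\le w_{\mathcal F}\|h\|_*$.

**Step 5: conclusion.** Put $w_I=1$ for blocks that are not isolated. We claim that every block satisfies
$$w_I\le CZ\lambda_I^\sigma\big(1+(P_ID_I^H)^{-\sigma}\big).\tag{3.7}$$
This is clear if $P_I/Q_I>\theta$. Otherwise $\lambda_I=P_I/Q_I$, and $\ell_I^H\le CZ/Q_I$ gives
$$(\ell_I/D_I)^{\sigma H}\le CZ\lambda_I^\sigma(P_ID_I^H)^{-\sigma}.$$
If $I$ is not isolated, the left side is bounded below by a constant. If $I$ is isolated, (2.1) gives $w_I\le\lambda_I^\sigma+(\ell_I/D_I)^{\sigma H}$. This proves (3.7).

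Finally, $P_ID_I^H=P_e\ell_e^H$ for one of the edges bordering $I$, and each edge borders at most two blocks. Multiplying (3.7) over all blocks and absorbing the powers of $Z$ into $e^{-c'Z^2}$ proves the lemma. ∎

### 3.3 Power counting

We first integrate over the times. In each chain, some edge has length at least $(t-s)/(N+1)$, and for this edge $\Psi(P_e\ell_e^H)\le Ce^{-c(P_e/\mu)^2}$. Each other edge contributes at most
$$\int_0^\infty\Psi(P_e\ell^H)\,d\ell=CP_e^{-1/H},$$
which is finite because $2\sigma H<1$.

Let $P^l_{\min}$ be the smallest $P_e$ in chain $l$. The time integral over that chain is then at most $C\mu^{1/H}e^{-c(P^l_{\min}/\mu)^2}\prod_{e\in l}P_e^{-1/H}$. Since $1-\frac1H=-a-\delta$, we obtain
$$\int\Big|\sum_pA\Big|\,dr\le C\mu^{-MN(a+\delta)}\Sigma,\qquad\Sigma=\sum_pW(p)\prod_e(P_e/\mu)^{-a-\delta}\prod_le^{-c(P^l_{\min}/\mu)^2}.$$
The next lemma therefore proves (3.2), and with it Proposition 3.1.

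**Lemma 3.3.** $\Sigma\le C\mu^{M(Na+d)}\log^C(2\Lambda)$.

*Proof.* In chain $l$ we have $|p_e|\le P^l_{\min}+N\Lambda$. The second factor in (3.1) is thus absorbed by the exponential, and we drop it.

The free variables are one jump per pair and the last momentum of each chain. Group each of them in cubes $\mu(z+[-\frac12,\frac12)^d)$, $z\in\mathbb Z^d$. A cube contains at most $C\mu^d$ lattice points. Since $a>0$, the sum of $\langle k\rangle^{2a-d}$ over it is at most $C\mu^{2a}\langle z\rangle^{2a-d}$. Each $p_e/\mu$ is within a bounded distance of the corresponding combination of the labels $z$. This extracts the factor $\mu^{M(Na+d)}$ and reduces the problem to $\mu=1$, with $|k_v|\le C\Lambda$.

Form a graph by attaching both ends of every chain to one additional vertex, the root. Its lines are the edges and the pairs. A configuration is a $\mathbb Z^d$-valued flow on this graph.

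Give an edge the scale $\lfloor\log_2P_e\rfloor$. Give a pair $\{v,w\}$ the scale $\lfloor\log_2\langle k_v\rangle\rfloor$, lowered if necessary so that each of $v,w$ is incident to an edge of at least that scale. Since $k_v$ is the difference of the two incident momenta, the scale is lowered by at most one.

Fix all the scales. For $n\ge1$, let $\Gamma_n$ be the subgraph of lines with scale at least $n$. Build a spanning tree by adding lines in order of decreasing scale. It restricts to a spanning forest of every $\Gamma_n$. A flow is determined by its values off the tree, so the number of flows with the given scales is at most $C\prod_n2^{d\operatorname{cyc}(\Gamma_n)}$, where $\operatorname{cyc}$ counts independent cycles.

Let $n_*$ be the maximum, over the chains, of the smallest edge scale in the chain. The given scales contribute at most $Ce^{-c4^{n_*}}\prod_{n\ge1}2^{\Omega_n}$, where
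$$\Omega_n=d\operatorname{cyc}(\Gamma_n)+(2a-d)\,\#\{\text{pairs}\}-(a+\delta)\,\#\{\text{edges}\}+\delta\,\#\{\text{last edges}\}-\sigma\beta_n.$$
All counts refer to $\Gamma_n$, and $\beta_n$ is the number of blocks whose inner edges all lie in $\Gamma_n$ while their bordering edges do not. Clearly $\Omega_n\le C$. We claim that
$$\Omega_n\le0\quad\text{for }n>n_*.\tag{3.8}$$

For such $n$, no chain lies entirely in $\Gamma_n$. The edges of $\Gamma_n$ form maximal runs inside the chains. Call a run *interior* if it does not touch the root. Every pair in $\Gamma_n$ has both ends on runs.

Consider a nontrivial component of $\Gamma_n$ with $\mathsf r$ interior runs, $\mathsf e$ edges and $\mathsf w$ pairs. It has $\mathsf e+\mathsf r$ vertices other than the root, so $2\mathsf w\le\mathsf e+\mathsf r$.

If the component contains the root, it has $\mathsf w-\mathsf r$ independent cycles and at most $\mathsf e-\mathsf r$ last edges. Its contribution to $\Omega_n$ is at most
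$$2a\mathsf w-d\mathsf r-(a+\delta)\mathsf e+\delta(\mathsf e-\mathsf r)\le(a-\delta-d)\mathsf r\le0.$$

Otherwise it has $\mathsf w-\mathsf r+1$ independent cycles, no last edge, and $\mathsf e\ge\mathsf r$. Apart from the term $-\sigma\beta_n$, it contributes
$$2a\mathsf w-d(\mathsf r-1)-(a+\delta)\mathsf e\le(a-\delta)\mathsf r-d(\mathsf r-1).$$

- If $\mathsf r\ge2$, this is nonpositive by (2.1).
- If $\mathsf r=1$ and $2\mathsf w\le\mathsf e$, the left side is at most $-\delta\mathsf e$.
- If $\mathsf r=1$ and $2\mathsf w=\mathsf e+1$, the vertices of the run form a union of pairs. They form a block, because a cut would give an inner edge the same momentum as the bordering edges, which are not in $\Gamma_n$. This block is counted by $\beta_n$, which compensates the contribution $a-\delta\le\sigma$.

This proves (3.8). All scales are at most $n_*+C\log(2\Lambda)$. Summing over them gives the bound
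$$C\sum_{n_*\ge0}\big(n_*+\log(2\Lambda)\big)^C2^{Cn_*}e^{-c4^{n_*}}\le C\log^C(2\Lambda).\qquad∎$$

## 4. Stability of the law

### 4.1 Short time intervals

Let $f=(b,g)$ be an extended drift with $f=\Pi_\Lambda f$, and let $\Phi_{s,t}$ be the flow of (1.1). Define
$$U_{s,t}F(x)=\exp\Big(i\int_s^tg_r(\Phi_{s,r}(x))\,dr\Big)F(\Phi_{s,t}(x)).$$
Let $K^j_{s,t}$ be the kernels of Section 3, with all arguments equal to $f$.

**Lemma 4.1.** *Let $\kappa,A,R,\varepsilon>0$ and $M<\infty$. Suppose that $\mu=(t-s)^{-H}\ge\Lambda^\kappa$ and $[f]_{\gamma,\mu}\le R$. Then $\mathbb E[U_{s,t}|\mathcal G_{s,t}]$ has a kernel $K_{s,t}$. For every $N\ge N_0(\kappa,A)$,*
$$\Big\|\,\Big|K_{s,t}-\sum_{j=0}^NK^j_{s,t}\Big|_\mu\Big\|_M\le C\mu^{-A},\qquad\big\|\,|K^j_{s,t}|_\mu\big\|_M\le C\mu^{d-j\delta+\varepsilon}.$$

*Proof.* The second bound is Proposition 3.1, applied with $\Lambda\vee\mu$ in place of $\Lambda$.

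For smooth $F$, differentiating $r\mapsto U_{s,r}\mathsf T_{r,t}F$ gives
$$U_{s,t}=\mathsf T_{s,t}+\int_s^tU_{s,r}V_r\mathsf T_{r,t}\,dr.$$
Iterate this identity. Since $\mathcal G_{s,t}\subset\mathcal G_{r,t}$ and $U_{s,r}$ is $\mathcal G_{r,t}$-measurable, we get
$$K_{s,t}-\sum_{j=0}^NK^j_{s,t}=\int_s^t\mathbb E\big[U_{s,r}V_rK^N_{r,t}\,\big|\,\mathcal G_{s,t}\big]\,dr,$$
where the operators act on the first variable. The operator $U_{s,r}$ is a contraction for $|\cdot|_\mu$.

Put $\mu_r=(t-r)^{-H}\ge\mu$. Then $\Lambda\le\mu_r^{1/\kappa}$ and $|\cdot|_\mu\le\mu_r^\delta|\cdot|_{\mu_r}$. All $L^M$ norms of $\|b_r\|_{L^\infty}+\mu^{-1}\|g_r\|_{L^\infty}$ are at most $C\Lambda^{a+d}$. Proposition 3.1 on $[r,t]$ therefore gives
$$\big\|\,|V_rK^N_{r,t}|_\mu\big\|_M\le C\mu_r^{C_0-N\delta},$$
with $C_0$ independent of $N$. Take $N\delta\ge C_0+A$. ∎

### 4.2 Arbitrary time intervals

Let $\mathbf t=(t_1,\dots,t_m)$ with $0=t_0<t_1<\dots<t_m\le1$. For a spatially smooth extended drift, define a complex measure on $(\mathbb T^d)^m$ by
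$$\nu^f_{x,\mathbf t}(F)=\mathbb E\Big[F(X_{t_1},\dots,X_{t_m})\exp\Big(i\int_0^{t_m}g_r(X_r)\,dr\Big)\Big].\tag{4.1}$$
Write $d_{\mathbf t}(f,f')=\big\|\sup_x\|\nu^f_{x,\mathbf t}-\nu^{f'}_{x,\mathbf t}\|_{TV}\big\|_M$.

**Proposition 4.2.** *For every extended drift with $[f]_{\gamma,1}<\infty$, the measures $\nu^{\Pi_\Lambda f}_{x,\mathbf t}$ converge in this distance as $\Lambda\to\infty$. The limit, denoted $\nu^f_{x,\mathbf t}$, agrees with (4.1) if $f$ is smooth.*

*Moreover, for $0<\rho<\min\{1,\gamma-\gamma_c\}$ there is $\kappa_0>0$ with the following property. If $\Lambda\ge1$, $\min_i(t_i-t_{i-1})\ge\Lambda^{-\kappa_0/H}$ and*
$$[f]_{\gamma,\Lambda^{\kappa_0}}+[f']_{\gamma,\Lambda^{\kappa_0}}+\Lambda\,[f-f']_{\gamma-1,\Lambda^{\kappa_0}}\le R,$$
*then $d_{\mathbf t}(f,f')\le C\Lambda^{-\rho}$, with $C=C(\rho,M,R)$.*

Note that $[f-f']_{\gamma-1,\mu}\le C\Lambda^{-1}[f]_{\gamma,\mu}$ when $f'=\Pi_\Lambda f$, and also when $f'$ is obtained from $f$ by a cutoff at level $n\ge\Lambda$.

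*Proof.* We may assume $\Lambda\ge2$. Choose $\gamma'$ and $\kappa_0$ with
$$\rho<\gamma-\gamma'<\min\{1,\gamma-\gamma_c\},\qquad\kappa_0(d+1/H)=\gamma-\gamma'-\rho.$$
By interpolation, $[f-f']_{\gamma',\Lambda^{\kappa_0}}\le C\Lambda^{\gamma'-\gamma}$.

Suppose first that $f$ and $f'$ have frequencies at most $2\Lambda$. Refine $\mathbf t$ to a partition whose intervals have lengths between $\frac12\Lambda^{-\kappa_0/H}$ and $\Lambda^{-\kappa_0/H}$. On such an interval $[s,t]$ we have $\Lambda^{\kappa_0}\le\mu\le2\Lambda^{\kappa_0}$.

Apply Lemma 4.1 with exponent $\gamma'$ to both fields. The terms of order zero coincide. By multilinearity, each other difference is a sum of Duhamel terms in which one argument is $f-f'$. Proposition 3.1 and a large choice of $A$ give
$$\big\|\,\|K_{s,t}-K'_{s,t}\|_{L^\infty}\big\|_M\le C\Lambda^{\gamma'-\gamma+\kappa_0d}.\tag{4.2}$$

Now replace $f'$ by $f$ one interval at a time. For $|F|\le1$, the change of (4.1) caused by $[s,t]$ has the form
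$$\mathbb E\big[(U_{s,t}-U'_{s,t})\tilde F(X_s)\big].$$
The random function $\tilde F$ collects the earlier positions, the later flow, and the phases outside $[s,t]$. It is bounded by $1$. Both $\tilde F$ and $X_s$ are $\mathcal G_{s,t}$-measurable, because the flow over an interval depends only on the increments of $B$ in that interval.

The change is therefore at most $(2\pi)^d\,\mathbb E\|K_{s,t}-K'_{s,t}\|_{L^\infty}$. Summing (4.2) over at most $2\Lambda^{\kappa_0/H}$ intervals gives $d_{\mathbf t}(f,f')\le C\Lambda^{-\rho}$.

For general $f$, this shows that $d_{\mathbf t}(\Pi_Lf,\Pi_{L'}f)\le CL^{-\rho}$ whenever $\Lambda\le L\le L'\le2L$. Hence the limit exists and $d_{\mathbf t}(\Pi_\Lambda f,f)\le C\Lambda^{-\rho}$. For smooth $f$, the limit equals (4.1) by stability of ODEs. The triangle inequality through $\Pi_\Lambda f$ and $\Pi_\Lambda f'$ completes the proof. ∎

## 5. Well-posedness and regularity of the density

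Fix $\rho$ and $\kappa_0$ as in Proposition 4.2. Write $\psi^n=X^n-x-B$ and $b^\infty=b$.

### 5.1 Proof of Theorem 1.2

**Tightness.** Fix $m\ge1$, $s<t$, $\mu=(t-s)^{-H}$, and $\zeta\in\mathbb R^d$ with $|\zeta|\le\mu$. Write $(2-2\cos z)^m=\sum_{|l|\le m}c_le^{ilz}$. Then $\sum_lc_ll^j=0$ for $0\le j<2m$. For $n\in\mathbb N\cup\{\infty\}$, set
$$f_{n,l}=(b^n,\ l\mathbf 1_{[s,t]}\zeta\cdot b^n),\qquad S_n=\sup_x\Big|\sum_lc_l\,\nu^{f_{n,l}}_{x,1}(1)\Big|.$$
For finite $n$, this equals $\sup_x\mathbb E\big[(2-2\cos(\zeta\cdot(\psi^n_t-\psi^n_s)))^m\big]$.

Let $\Lambda=\mu^{1/\kappa}$, where $\kappa\le\kappa_0$ and $\rho/\kappa\ge2m\delta$. By Proposition 4.2, replacing $f_{n,l}$ by $\Pi_\Lambda f_{n,l}$ costs at most $C\mu^{-2m\delta}$.

For the truncated field, $\nu_{x,1}(1)=\mathbb E\int K_{s,t}(X_s,y)\,dy$, and $X_s$ does not depend on $l$. In the expansion of Lemma 4.1, $K^j_{s,t}$ is a polynomial in $l$ of degree at most $j$. All terms with $j<2m$ therefore cancel, and
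$$\|S_n\|_M\le C\mu^{d+1-2m\delta}\quad\text{uniformly in }n\le\infty.$$

Also $\|S_n-S_\infty\|_M\le Cn^{-\rho}$ for $n\ge\Lambda$. Summing $M$-th powers separately over $n<\Lambda$ and $n\ge\Lambda$, with $M$ large, gives
$$\big\|\sup_nS_n\big\|_M\le C\Lambda^{1/M}\mu^{d+1-2m\delta}\le C\mu^{d+2-2m\delta}.$$

The average of $(2-2\cos(\zeta\cdot z))^m$ over $|\zeta|\le\mu$ is at least $c\min\{1,\mu|z|\}^{2m}$. Let $H<\alpha<H(1+\delta)=1+\gamma H$. For $m$ large, Markov's inequality yields
$$\mathbf E\sup_{n,x}\mathbb P\big(|\psi^n_t-\psi^n_s|>(t-s)^\alpha\big)\le C\mu^{d+2-2m(1+\delta-\alpha/H)}\le C(t-s)^2.$$
Thus the sum of these suprema over all dyadic intervals is finite for almost every $b$. By dyadic chaining, the $\alpha$-Hölder norms of $\psi^n$ are then bounded in $\mathbb P$-probability, uniformly in $n$ and $x$. This gives tightness, and the stated regularity of every limit point.

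**Convergence.** Let $\mathbf t$ be rational, and let $\zeta:[0,1]\to\mathbb R^d$ be a step function with rational values and jump times. Proposition 4.2 gives
$$d_{\mathbf t}\big((b^n,\zeta\cdot b^n),(b,\zeta\cdot b)\big)\le Cn^{-\rho}$$
for every $M$. By the Borel–Cantelli lemma, almost surely all these measures converge, uniformly in $x$. Their limits do not depend on $\chi$.

For any limit point, the limits determine the law of the continuous process $(X\bmod2\pi,\ X-x-B)$. Since $X_0=x$, they determine the law of $(X,B)$. This proves (a). The same estimate with $\zeta=0$ and arbitrary $\mathbf t$ gives (1.2).

**The equation.** Let $W^B$ be the Brownian motion in the Volterra representation of $B$. Its increments after time $t$ are independent of $(X^n,B,W^B)$ up to time $t$. The law of $(B,W^B)$ is fixed, and independence passes to weak limits. So $B$ is an fBm for the filtration of $(X,B)$.

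Put $E^n_t=X_t-x-B_t-\int_0^tb^n_r(X_r)\,dr$. Letting $n'\to\infty$ in (4.1) for $f=(b^{n'},\zeta\cdot(b^{n'}-b^n))$ gives
$$\mathbb Ee^{i\zeta\cdot E^n_t}=\nu_{x,t}^{(b,\,\zeta\cdot(b-b^n))}(1).$$
Compare this with $\nu_{x,t}^{(b,0)}(1)=1$ by Proposition 4.2, and average over $|\zeta|\le1$. For fixed $t>0$ we obtain
$$\big\|\sup_x\mathbb E\min\{1,|E_t^n|^2\}\big\|_M\le Cn^{-\rho}.$$
So, almost surely, $E^n_t\to0$ in probability for all $x$ and all rational $t$.

The tightness argument applies unchanged to $f_{n,l}=(b,\ l\mathbf 1_{[s,t]}\zeta\cdot b^n)$. It shows that the processes $\int_0^\cdot b^n_r(X_r)\,dr$ are tight. Hence the convergence is uniform in $t$, which proves (b). ∎

### 5.2 Proof of Theorem 1.4

Let $p_t^\Lambda$ be the density for the drift $\Pi_\Lambda b$. Put $\mu=t^{-H}$ and $\Lambda_0=\mu^{1/\kappa}$, with $\kappa\le\kappa_0$ to be chosen. Since $\mathbb EK^0_{0,t}(x,y)=\mathfrak g_t(y-x)$, Lemma 4.1 on $[0,t]$ and interpolation give
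$$\Big\|\sup_x\|p^{\Lambda_0}_t(x,\cdot)-\mathfrak g_t(\cdot-x)\|_{\mathcal B^\eta_\infty}\Big\|_M\le C\mu^{d+\eta-\delta+\varepsilon}.\tag{5.1}$$

For $\Lambda\ge\Lambda_0$, let $s=t-\Lambda^{-\kappa/H}\ge0$. Then $p^\Lambda_t(x,\cdot)=\mathbb EK_{s,t}(X_s,\cdot)$. Lemma 4.1 and Proposition 4.2 give, respectively,
$$\Big\|\sup_x\|p^\Lambda_t\|_{\mathcal B^\delta_\infty}\Big\|_M\le C\Lambda^{\kappa(d+\delta+1)},\qquad\Big\|\sup_x\|p^{2\Lambda}_t-p^\Lambda_t\|_{L^1}\Big\|_M\le C\Lambda^{-\rho}.$$

Since $L^1\subset\mathcal B^{-d}_\infty$, we have
$$\|h\|_{\mathcal B^\eta_\infty}\le C\|h\|_{L^1}^\vartheta\|h\|_{\mathcal B^\delta_\infty}^{1-\vartheta},\qquad\vartheta=\frac{\delta-\eta}{\delta+d}.$$
Choose $\kappa$ so that $\kappa(d+\delta+1)\le\rho\vartheta/2$. Then
$$\Big\|\sup_x\|p^{2\Lambda}_t-p^\Lambda_t\|_{\mathcal B^\eta_\infty}\Big\|_M\le C\Lambda^{-\rho\vartheta/2}.$$
The sum over $\Lambda=2^j\Lambda_0$ is at most $C\Lambda_0^{-\rho\vartheta/2}\le C\mu^{-\delta}$. By Proposition 4.2, the limit is the density of $X_t$. Adding (5.1) concludes the proof. ∎

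## 6. Counterexamples

*Proof of Theorem 1.5.* Let $a=-\gamma$. Choose $z>\max\{1/H,1+a\}$, with $z<2a+1$ in case (a) and $z<2a$ in case (b). The assumptions make this possible.

For $j\ge1$, let $\Lambda=\Lambda_j=2^{j^2}$ and cut $I_j=[2^{-j},2^{1-j})$ into equal cells of length $\tau\asymp\Lambda^{-z}$. To each cell attach an independent scalar stationary Gaussian field $h$ with
$$\mathbf E|\hat h(k)|^2=|k|^{2a-d}\mathbf 1_{\Lambda/2<|k|\le\Lambda}.$$
Let $b_t=(f_t,0,\dots,0)$, where on each cell:

- in case (a), $f_t=h$ on the first half and $f_t=\Lambda^{-1}\partial_1h$ on the second half;
- in case (b), $f_t=h$ throughout.

Then $[b]_\gamma\le1$. The field is stationary, and it is even in case (b). By Bernstein's inequality, $\|\nabla^ih\|_{L^\infty}=O(\Lambda^{a+i+\varepsilon})$ in every $L^M(\mathbf P)$.

Fix a path of $B$ that is $\alpha$-Hölder with $\alpha z>1$, and take $n=\Lambda_j$. Then $b^n=b$ on $I_j$. Let $Y$ be the increment of the first coordinate of $X^n-B$ over a cell of $I_j$. By stationarity, these increments are independent under $\mathbf P$, and their laws do not depend on the starting positions.

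If the cell starts at time $s$ and position $y$, put $y_r=y+B_r-B_s$. Taylor's formula gives, in every $L^M(\mathbf P)$,
$$Y=\int f_r(y_r)\,dr+\iint_{r'<r}\partial_1f_r(y_r)f_{r'}(y_{r'})\,dr'\,dr+O(\tau^3\Lambda^{3a+2+\varepsilon}).$$
Both $\Lambda\tau^\alpha$ and $\tau\Lambda^{1+a}$ decay as powers of $\Lambda$. So the remainder is $o(\tau^2\Lambda^{2a+1})$, and replacing $y_r$ by $y$ changes the two integrals by $o(\tau\Lambda^a)$ and $o(\tau^2\Lambda^{2a+1})$ respectively. Consequently
$$\operatorname{Var}Y\asymp\tau^2\Lambda^{2a},\qquad\mathbf E|Y|^3\le C\tau^3\Lambda^{3a}.$$

Let $Y_j$ be the sum of the increments over $I_j$. Its variance is of order $2^{-j}\Lambda^{2a-z}$. In case (b) this diverges, and the Berry–Esseen theorem gives $\mathbf P(|Y_j|\le1)\to0$.

In case (a), the first integral has mean zero. Since $\mathbf E[h\,\partial_1h]=\mathbf E[\partial_1h\,\partial_1^2h]=0$, the second gives
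$$\mathbf EY=-\frac{\tau^2}{4\Lambda}\mathbf E|\partial_1h(0)|^2\,(1+o(1)).$$
Thus $|\mathbf EY_j|\asymp2^{-j}\Lambda^{2a+1-z}$. This diverges and dominates the standard deviation, so again $\mathbf P(|Y_j|\le1)\to0$.

In both cases, Fubini's theorem and Fatou's lemma show that $\liminf_j\mathbb P(|Y_j|\le1)=0$ for almost every $b$. As $|I_j|\to0$, the laws of $X^n$ are not tight. ∎

## Appendix A. Auxiliary results for fBm

*Proof of Lemma 2.1.* It suffices to treat one coordinate. For a step function $h$ with Fourier transform $\hat h$, the spectral representation of fBm gives $\|\int h\,dB\|_2^2=c_H\int|\hat h(\lambda)|^2|\lambda|^{1-2H}d\lambda$. By the Cauchy–Schwarz inequality and scaling, for $\varphi\in C_c^\infty(\mathbb R)$ and $L>0$,
$$\Big|\int h(r)\,\varphi\Big(\frac{r-u}L\Big)dr\Big|\le C_\varphi L^{1-H}\Big\|\int h\,dB\Big\|_2.\tag{A.1}$$

(a) The conditional variance is the infimum of $\|\int h\,dB\|_2^2$ over step functions $h$ that agree with $p$ on $[s,t]$. Apply (A.1) to a bump function supported in $J$, with $L=|J|$.

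(b) Let $J'=[u,v]$ and $\Theta(z)=H\operatorname{sgn}(z)|z|^{2H-1}$. Then
$$\mathbb E\xi_J\xi_{J'}=|J|^{-H}|J'|^{-H}\int_J\big(\Theta(r-u)-\Theta(r-v)\big)\,dr.$$
If $|J'|\le D$, the integrand is bounded by $C|J'|D^{2H-2}$. If $|J'|>D$, it is bounded by $CD^{2H-1}$ for $H\le\frac12$, and by $C|J'|^{2H-1}$ for $H>\frac12$. In all cases it is bounded by $C|J'|^HD^{H-1}$.

(c) The same integrand is now always bounded by $C|J'|D^{2H-2}$.

(d) If $h$ vanishes on $[s,t]$, then
$$\mathbb E\Big[\xi_J\int h\,dB\Big]=H(2H-1)|J|^{-H}\int_J\int h(r')|r-r'|^{2H-2}\,dr'\,dr.$$
A dyadic partition of unity gives a fixed $\varphi\in C_c^\infty(\mathbb R)$ such that
$$|z|^{2H-2}=\sum_{j\ge0}(2^jD)^{2H-2}\varphi\big(z/(2^jD)\big)\quad\text{for }|z|\ge D.$$
By (A.1), the inner integral is bounded by $CD^{H-1}\|\int h\,dB\|_2$. Taking the supremum over $h$ proves (d). ∎

## References

[1] L. Anzeletti, L. Galeati, A. Richard, E. Tanré, *On the density of singular SDEs with fractional noise and applications to McKean–Vlasov equations*, arXiv:2506.11900.

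[2] H. Bahouri, J.-Y. Chemin, R. Danchin, *Fourier Analysis and Nonlinear Partial Differential Equations*, Springer, 2011.

[3] J. Bricmont, A. Kupiainen, *Random walks in asymmetric random environments*, Comm. Math. Phys. 142 (1991).

[4] T. Brox, *A one-dimensional diffusion process in a Wiener medium*, Ann. Probab. 14 (1986).

[5] O. Butkovsky, K. Lê, T. Matsuda, *Strong well-posedness and path-by-path uniqueness for fractional SDEs with integrable drifts*, arXiv:2611.16344.

[6] O. Butkovsky, L. Mytnik, *Weak uniqueness for singular stochastic equations*, arXiv:2405.13780.

[7] G. Cannizzaro, K. Chouk, *Multidimensional SDEs with singular drift and universal construction of the polymer measure with white noise potential*, Ann. Probab. 46 (2018).

[8] R. Catellier, M. Gubinelli, *Averaging along irregular curves and regularisation of ODEs*, Stochastic Process. Appl. 126 (2016).

[9] A. Chandra, M. Hairer, *An analytic BPHZ theorem for regularity structures*, arXiv:1612.08138.

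[10] F. Delarue, R. Diel, *Rough paths and 1d SDE with a time dependent distributional drift: application to polymers*, Probab. Theory Related Fields 165 (2016).

[11] L. Erdős, H.-T. Yau, *Linear Boltzmann equation as the weak coupling limit of a random Schrödinger equation*, Comm. Pure Appl. Math. 53 (2000).

[12] J. Feldman, J. Magnen, V. Rivasseau, R. Sénéor, *Bounds on completely convergent Euclidean Feynman graphs*, Comm. Math. Phys. 98 (1985).

[13] L. Galeati, M. Gerencsér, *Solution theory of fractional SDEs in complete subcritical regimes*, Forum Math. Sigma 13 (2025).

[14] L. Gräfner, N. Perkowski, *Weak well-posedness of energy solutions to singular SDEs with supercritical distributional drift*, arXiv:2407.09046.

[15] M. Hairer, *A theory of regularity structures*, Invent. Math. 198 (2014).

[16] Z. Hao, X. Zhang, *SDEs with supercritical distributional drifts*, arXiv:2312.11145.

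[17] E. Hess-Childs, K. Rowan, *Sharp pathwise nonuniqueness for additive SDEs*, arXiv:2604.23883.

[18] H. Kremp, N. Perkowski, *Rough weak solutions for singular Lévy SDEs*, Probab. Theory Related Fields (2025).

[19] L. D. Pitt, *Local times for Gaussian vector fields*, Indiana Univ. Math. J. 27 (1978).

[20] A.-S. Sznitman, O. Zeitouni, *An invariance principle for isotropic diffusions in random environment*, Invent. Math. 164 (2006).
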